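# The Yau–Tian–Donaldson correspondence in a single exponent, and Zariski openness of the cscK condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The coercivity threshold of the Mabuchi functional of a polarised manifold is computed, up to an error $O(r^{-\gamma})$, by the test configurations of one exponent $r$. The error bound is uniform over manifolds of given dimension and degree. Hence one projective embedding suffices to certify the existence of a constant scalar curvature Kähler (cscK) metric. We deduce that in any smooth polarised family the cscK locus is constructible, and that its part with finite automorphism group is Zariski open.

## 1. Introduction

Let $X$ be a connected complex projective manifold of dimension $n\ge1$ and $L$ an ample line bundle. Replacing $L$ by a multiple, we assume throughout that

$$L\text{ is very ample and }L\pm K_X\text{ are ample.}\tag{N}$$

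Put $V=L^n$. The group $\operatorname{Aut}(X,L)$ is understood to contain the scalars $\mathbb C^*$. Fix a compact subgroup $H\subset\operatorname{Aut}(X,L)$ and a torus $T$ in the centre of $H$. Both may be trivial.

Let $\mathcal H^H$ be the space of $H$-invariant Kähler potentials, and $\mathcal H^H_r$ the subspace of Fubini–Study potentials given by bases of $H^0(X,rL)$. Let $M$ be the Mabuchi functional and $J_T(\varphi)=\inf_{g\in T^{\mathbb C}}J(g\cdot\varphi)$.

An $H$-equivariant test configuration *of exponent $r$* is the degeneration given by a one-parameter subgroup of $\mathrm{GL}(H^0(X,rL))$ commuting with $H$. It has a non-Archimedean Mabuchi invariant $M^{\rm NA}$. Its reduced norm $J_T^{\rm NA}$ is the infimum of $J^{\rm NA}$ over real twists by $T$. Define

$$\begin{aligned}
\sigma&=\sup\{\delta: M-\delta J_T\text{ is bounded below on }\mathcal H^H\},\\
\sigma_r&=\sup\{\delta: M-\delta J_T\text{ is bounded below on }\mathcal H^H_r\},\\
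\sigma_r^{\rm tc}&=\sup\{\delta: M^{\rm NA}\ge\delta J_T^{\rm NA}\text{ for all $H$-equivariant test configurations of exponent }r\}.
\end{aligned}$$

The slope formulas (2.8) below give $\sigma\le\sigma_r\le\sigma_r^{\rm tc}$.

### Previous results

- If $H=T$ is a maximal compact torus, then $c_1(L)$ contains a cscK metric if and only if $\sigma>0$. This is due to Berman–Darvas–Lu and Chen–Cheng [BDL2, CC]; see [He, AJL, DJL] for this equivariant form.
- Dervan–Reboulet [DR] proved that $\inf_r\sigma_r>0$ is equivalent to uniform K-polystability with respect to arcs of all exponents. Remark 2 compares our conventions.
- Boucksom–Jonsson [BJ] and Darvas–Zhang [DZ] characterised the existence of cscK metrics by $\widehat K$-stability and $K^\beta$-stability respectively. Trusiani [Tr] then proved the uniform Yau–Tian–Donaldson conjecture, which says that $\inf_r\sigma_r^{\rm tc}>0$ implies $\sigma>0$. Each of these criteria involves degenerations of unbounded exponent.
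- For finite automorphism groups, Zariski openness is known for Kähler–Einstein Fano manifolds [Do, Od]. For cscK metrics it is known under an a priori Ricci bound [Do], and for surfaces under a Sobolev bound [ZZ]. Without such assumptions, Dervan [Der] proved that the cscK locus is a countable intersection of Zariski open sets.

### New results

Put $\gamma=\dfrac1{(n+1)8^{n+1}}$.

**Theorem A.** *There are constants $C,r_0$, depending only on $n$ and $V$, such that for all $r\ge r_0$ and $\delta\in\mathbb R$,*
$$\sigma_r^{\rm tc}\ge\delta\quad\Longrightarrow\quad\sigma\ge\delta-C(1+\delta^2)\,r^{-\gamma}.$$

Compared with [DR], the hypothesis concerns test configurations of one exponent instead of arcs of all exponents, and the conclusion concerns all invariant Kähler potentials. Letting $r\to\infty$ gives $\lim\sigma_r=\lim\sigma_r^{\rm tc}=\sigma$. This recovers the difficult implications of [DR] and [Tr] quoted above, neither of which we use.

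Enlarge $r_0$ so that $3Cr_0^{-\gamma}\le1$.

**Corollary B.** *Let $H=T$ be a maximal compact torus of $\operatorname{Aut}(X,L)$. The following are equivalent.*

1. *The class $c_1(L)$ contains a cscK metric.*
2. *For one $r\ge r_0$, the function $M-3Cr^{-\gamma}J_T$ is bounded below on $\mathcal H_r^T$.*
3. *For one $r\ge r_0$, all $T$-equivariant test configurations of exponent $r$ satisfy $M^{\rm NA}\ge3Cr^{-\gamma}J_T^{\rm NA}$.*

Indeed, (1) gives $\sigma>0$, hence (2) for large $r$. Taking slopes gives (3). By Theorem A, (3) gives $\sigma\ge Cr^{-\gamma}>0$.

**Theorem C.** *Let $(X_b,L_b)_{b\in B}$ be a smooth projective family of polarised manifolds over a complex algebraic variety. The set of $b$ such that $c_1(L_b)$ contains a cscK metric is constructible. Its subset where $\operatorname{Aut}(X_b,L_b)/\mathbb C^*$ is finite is Zariski open in $B$.*

Both theorems come from the construction that proves the following estimate. It serves as a substitute for the partial $C^0$-estimate in Tian's programme, as described in [DR].

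**Theorem D.** *For each $r\ge r_0$ there is a constant $A_r$ such that every $\varphi\in\mathcal H^H$ admits $u\in\mathcal H_r^H$ with*
$$\max\{M(u)-M(\varphi),\ |J_T(u)-J_T(\varphi)|,\ I(u,\varphi)\}\le Cr^{-\gamma}\operatorname{Ent}(\varphi)+A_r .$$

We make no attempt to optimise $\gamma$.

**Method.** We first regularise $\varphi$ by an Aubin–Yau equation, following Berman and Darvas–Zhang [DZ]. We then construct a Fubini–Study potential $\chi$ of controlled degree whose volume form nearly dominates the regularised one. Inserting $\chi$ into the weight of a Bergman kernel gives an approximation whose error in energy is much smaller than $\operatorname{Ent}(\varphi)/r$. At that precision, the upper Ricci bound for Fubini–Study metrics controls the entropy. This last step is an analytic relative of Trusiani's discrepancy estimate.

## 2. Preliminaries

Let $dd^c=\frac i{2\pi}\partial\bar\partial$. Choose $H$-invariant Kähler forms $\omega_\pm\in c_1(L\pm K_X)$. Put $\omega=(\omega_++\omega_-)/2$ and $\theta=(\omega_+-\omega_-)/2$, so that $-\omega\le\theta\le\omega$. Give $L$ an invariant metric of curvature $\omega$. Let $\mu$ be the probability volume form with $\operatorname{Ric}\mu=-\theta$. The thresholds do not depend on these choices.

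**Constants.** We write $a\lesssim b$, or $a\le Cb$, when the constant depends **only on $n$ and $V$**. A term $O(1)$ may depend on $X,L,H$, the reference data and $r$, but never on the potentials considered. All auxiliary multiples of $L$ will have exponent at most $r$. The sup norm is written $\|\cdot\|$.

For $u,v$ in the space $\mathcal E^1$ of finite energy $\omega$-psh functions, put $\omega_u=\omega+dd^cu$, $\mu_u=\omega_u^n/V$ and $F_u=\log(\mu_u/\mu)$. Set

$$E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},\qquad J(u)=\int u\,\mu_0-E(u),$$

$$I(u,v)=\int(u-v)(\mu_v-\mu_u),\qquad \operatorname{Ent}(u)=\int F_u\,\mu_u\in[0,\infty].$$

The entropy is $+\infty$ if $\mu_u$ is not absolutely continuous. Up to an additive constant, $M=\operatorname{Ent}+R$, where

$$R(u)=\hat s\,E(u)+\frac1V\sum_{j=0}^{n-1}\int u\,\theta\wedge\omega_u^j\wedge\omega^{n-1-j},\qquad \hat s=-\frac{nK_X\cdot L^{n-1}}V\in[-n,n].$$

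We use the following standard facts [BBEGZ, Da]. The functional $E$ is increasing, $J$ is convex, and

$$\int(u-v)\mu_u\le E(u)-E(v)\le\int(u-v)\mu_v,\tag{2.1}$$

$$J(u)\le I(u,0)\le(n+1)J(u),\qquad J(u)=\sup u-E(u)+O(1).\tag{2.2}$$

Jensen's inequality gives

$$\int g\,\mu_u\le\operatorname{Ent}(u)+\log\int e^g\mu.\tag{2.3}$$

Since $L$ is very ample, positive currents in $c_1(L)$ have Lelong numbers at most $V$. The uniform Skoda theorem [Ze] therefore gives

$$\int e^{(\sup u-u)/2V}\mu=O(1)\quad\text{for all $\omega$-psh }u.\tag{2.4}$$

Combining these facts,

$$\int(\sup u-u)\mu_v\le2V\operatorname{Ent}(v)+O(1),\qquad J(v)\le2V\operatorname{Ent}(v)+O(1).\tag{2.5}$$

Write $|dg|_a^2=V^{-1}\int dg\wedge d^cg\wedge\omega_a^{n-1}$. By [BBEGZ, Theorem 1.8 and Lemma 1.9], with dimensional constants,

$$I(u,v)\lesssim I(u,a)+I(a,v),\qquad |d(u-v)|_a^2\lesssim I(u,v)^{2^{1-n}}\big(I(u,a)+I(v,a)\big)^{1-2^{1-n}}.$$

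The first of these is the *quasi-triangle inequality*.

**Lemma 1.** *Suppose $u,v,w\in\mathcal E^1$ all satisfy $J\le S$. Then*

(a) $\left|\int w(\mu_u-\mu_v)\right|\lesssim\sqrt{S\,I(u,v)}$;

(b) $|R(u)-R(v)|+|J_T(u)-J_T(v)|\lesssim S^{1-2^{-n}}I(u,v)^{2^{-n}}+O(1)$.

*In particular $|R|\lesssim J+O(1)$.*

*Proof.* By decreasing approximation we may compute with smooth potentials. Put $a=(u+v)/3$, so that $3\omega_a=\omega+\omega_u+\omega_v$. All mutual $I$-distances among $0,u,v,w$ and their convex combinations are $\lesssim S$. Integration by parts and Cauchy–Schwarz bound the integral in (a) by $C|dw|_aI(u,v)^{1/2}$. Since $|dw|_a^2\lesssim S$, this proves (a).

Along $u_t=tu+(1-t)v$, the derivatives of $J$ and $R$ are
$$\int(u-v)(\mu_0-\mu_{u_t})\qquad\text{and}\qquad\frac1V\int(u-v)(\hat s\,\omega_{u_t}^n+n\theta\wedge\omega_{u_t}^{n-1}).$$
If $\omega_{u_t}$ is replaced by $\omega$, the first becomes $0$. The second becomes $O(1)$, being an integral against a fixed smooth form of total mass zero. By integration by parts, Cauchy–Schwarz and $0\le\theta+\omega\le2\omega$, this replacement changes each derivative by at most $C|d(u-v)|_a|du_t|_a$. This proves (b) for $R$ and $J$.

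The infimum defining $J_T(u)$ may be restricted to those $g$ with $J(g\cdot u)\le S$. For these, $I(g\cdot u,g\cdot v)=I(u,v)$, hence $J(g\cdot v)\lesssim S$. Apply the estimate for $J$ to $g\cdot u$ and $g\cdot v$, and then exchange $u$ and $v$. ∎

**Fubini–Study potentials.** Let $\mathcal F_m\supset\mathcal H_m$ be the set of potentials $\chi=\frac1m\log\sum|s_j|^2$, where the sections $s_j$ of $mL$ embed $X$. We may take the $s_j$ linearly independent. In a local frame, Lagrange's identity reads

$$m\omega_\chi=\frac i{2\pi}\,\frac{\sum_{j<k}(s_jds_k-s_kds_j)\wedge\overline{(s_jds_k-s_kds_j)}}{(\sum|s_j|^2)^2}.\tag{2.6}$$

We have

$$dd^cF_\chi\ge-(n+1)m\,\omega_\chi-\omega,\qquad F_\chi\le2nm\operatorname{osc}\chi+O(1).\tag{2.7}$$

The first inequality follows from the Gauss equation, which gives $\operatorname{Ric}\omega_\chi\le(n+1)m\omega_\chi$. For the second, normalise $\sup\chi=0$. The $s_j$ are then bounded in $C^1$, and (2.6) applies.

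Fix once and for all $\chi_0\in\mathcal H_1$ with $\chi_0\le0$. It need not be invariant.

**Slopes.** A *Bergman ray* in $\mathcal H^H_r$ is a path $u_t=\frac1r\log\sum e^{\lambda_jt}|s_j|^2$, where $(s_j)$ is an orthonormal basis for an $H$-invariant inner product and $\operatorname{diag}(\lambda_j)$ commutes with $H$. Rays with integer weights correspond to the $H$-equivariant test configurations of exponent $r$. By [BHJ], [Hi1] and [Li, Theorem 3.14], they satisfy

$$M(u_t)/t\to M^{\rm NA},\qquad J(u_t)/t\to J^{\rm NA},\qquad J_T(u_t)/t\to J_T^{\rm NA}.\tag{2.8}$$

Rational weights reduce to integer weights by rescaling $t$.

**Remark 2.** In [DR], $H$ is a maximal connected compact subgroup and $J$ is reduced by a maximal torus of $H$. On $\mathcal H^H$ this gives the same functional as reducing by the connected centre $T$. Indeed, $g\mapsto J(g^*\varphi)$ is geodesically convex and right $H$-invariant on the symmetric space $H\backslash H^{\mathbb C}$. Passing to the barycentre of an $H$-orbit does not increase it, and the $H$-fixed points come from $T^{\mathbb C}$.

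## 3. Two estimates for Bergman kernels

For a weight $\Phi$, put $\mathcal B_p(\Phi)=\log\sum|s_j|^2$, where $(s_j)$ is an orthonormal basis of $H^0(X,pL)$ for $\int|s|^2e^{-\Phi}\mu$. Then

$$\int e^{\mathcal B_p(\Phi)-\Phi}\mu=h^0(pL),\qquad\inf\Phi-O(1)\le\mathcal B_p(\Phi)\le\sup\Phi+O(1).\tag{3.1}$$

Functions in $\mathcal E^1$ have zero Lelong numbers, so all the $L^2$ norms below are finite.

We use the following case of the Ohsawa–Takegoshi–Manivel theorem [Dem, Theorem 4.1].

> Let $A,A'$ be smooth Hermitian line bundles on $X$ with curvatures $\Theta_{A'}\ge(n+1)\Theta_A\ge0$. Let $y_1,\dots,y_n\in H^0(X,A)$ satisfy $\sum|y_j|^2\le1$ and vanish transversally on a finite set containing $x$. Then there is $f\in H^0(X,K_X+A')$ with $f(x)\neq0$ and
> $$\int_X|f|^2\le C_n\,\frac{|f|^2(x)}{|dy_1\wedge\dots\wedge dy_n|^2(x)},$$
> where $C_n$ depends only on $n$.

This is the cited theorem for the section $y/e$ of $A^{\oplus n}$, with $\alpha=1$. Its curvature hypothesis holds because $\Theta_{A'}+n\,dd^c\log|y|^2\ge\Theta_A\ge0$.

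**Lemma 3.** *Let $v\in\mathcal E^1$, $\chi\in\mathcal F_m$ and $k\in\mathbb N$. Put $\Phi=kv+(n+1)m\chi$ and $p=k+(n+1)m+1$. Then*
$$\mathcal B_p(\Phi)\ge\Phi+F_\chi-C.$$

*Proof.* By decreasing approximation, assume that $v$ is smooth. Give $A=mL$ the metric $|\cdot|^2e^{-m\chi}$. Give $A'=pL-K_X$ the metric induced by $e^{-\Phi}$ and $\mu$. Then
$$\Theta_{A'}=k\omega_v+(n+1)m\omega_\chi+\omega-\theta\ge(n+1)\Theta_A.$$

Fix $x$. After a unitary change of the sections $y_0,y_1,\dots$ defining $\chi$, we have $y_j(x)=0$ for $j\ge1$ and $dy_j(x)=0$ for $j>n$. By (2.6), $|dy_1\wedge\dots\wedge dy_n|^2(x)$ is then a dimensional multiple of $(m\omega_\chi)^n(x)$. By Bertini's theorem, an arbitrarily small unitary change among the sections vanishing at $x$ makes $y_1,\dots,y_n$ transverse everywhere. The extension theorem and the extremal property of the Bergman kernel now give $e^{\mathcal B_p(\Phi)-\Phi}\mu\ge c_n(m\omega_\chi)^n\ge c_n\mu_\chi$ at $x$. ∎

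For $l\ge1$, put $l'=l+n+2$ and let $\mathcal Dv=\frac1l\mathcal B_{l'}(lv)$ be the Demailly approximation of $v$. Lemma 3 with $\chi=\chi_0$, together with (3.1), gives

$$v-O(1)\le\mathcal Dv\le\sup v+O(1),\qquad\int e^{l(\mathcal Dv-v)}\mu=O(1).\tag{3.2}$$

**Lemma 4.** *If $\sup v=0$, then $\|\mathcal Dv\|\lesssim l^nJ(v)+O(1)$.*

*Proof.* Only the lower bound needs proof. Suppose $\mathcal Dv(x)=-a\le0$. Write $e^{\chi_0}=\sum_{j\ge0}|z_j|^2$ with $z_j(x)=0$ for $j\ge1$, and set
$$w=\log\Big(e^{-la}|z_0|^2+\sum_{j\ge1}|z_j|^2\Big)\le0.$$
Since $e^{-lv}\ge1$, the sections defining $\mathcal Dv$ are bounded in $L^2(\mu)$, hence in $C^1$. Thus
$$e^{l\mathcal Dv}\le O(1)\big(e^{-la}+\operatorname{dist}(x,\cdot)^2\big)\le O(1)e^w,$$
and so $v\le w/l+O(1)$. Using $w\le0$ and $\omega_{w/l}\ge\omega_w/l$, we get
$$E(v)\le E(w/l)+O(1)\le\frac1{(n+1)Vl^{n+1}}\int w\,\omega_w^n+O(1).$$

Use the affine coordinates $\zeta_j=e^{la/2}z_j/z_0$. On $X\cap\{|\zeta|<1\}$ we have $w\le-la+\log2$ and $\omega_w\ge\frac14dd^c|\zeta|^2$. By Lelong's inequality, this set has $\omega_w^n$-mass at least $4^{-n}$. Hence $a\lesssim-l^nE(v)+O(1)$, and (2.2) finishes the proof. ∎

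## 4. Algebraic densities and logarithmic forms

We show that, near a general point, a given collection of sections has roughly constant size on a set whose volume is controlled by a logarithmic Jacobian. The construction is an elementary relative of cylindrical decomposition and of the complex cells of Binyamini–Novikov [BN].

We use the following observation twice.

**(∗)** *Let $f$ be continuous on a connected space, with $f^k+c_1f^{k-1}+\dots+c_k=0$ and $c_k\not\equiv0$. Suppose each $c_j\not\equiv0$ is nowhere zero and satisfies $\operatorname{osc}\log|c_j|\le a$. Then $\operatorname{osc}\log|f|$ is bounded in terms of $a$ and $k$.*

To see this, put $c_0=1$ and fix a point $x_0$. At every point, the two largest terms of the equation have absolute values within a factor $k$ of each other. So $\log|f|$ stays within a bounded distance of the finite set of numbers $\frac1{j-i}\log|c_j(x_0)/c_i(x_0)|$, for $i<j$ with $c_ic_j\not\equiv0$. Its image is connected, which proves (∗).

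Let $\Delta$ be the unit disc.

**Lemma 5.** *Let $\mathcal P$ be a finite set of nonzero polynomials on $\mathbb C^n$ whose degrees sum to at most $D$, where $D\ge1$. There is a finite set $\mathcal Q$ of nonconstant polynomials, with degrees summing to at most $nD^{2\cdot4^{n-1}}$, with the following property. For every $x$ outside a proper algebraic subset, there are $Q_1,\dots,Q_n\in\mathcal Q$ and an injective holomorphic map $\iota:\Delta^n\to\mathbb C^n$ with $\iota(0)=x$ such that*
$$\operatorname{osc}_{\Delta^n}\log|P\circ\iota|\le a\quad(P\in\mathcal P),\qquad\Big|\det\Big(\frac{\partial\log(Q_j\circ\iota)}{\partial w_k}(0)\Big)\Big|\ge a^{-1}.$$
*Here $a$ depends only on $n$ and $D$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. We may assume that $\mathcal P$ contains a nonconstant polynomial. Let $P_0$ be the product of the distinct irreducible factors of the members of $\mathcal P$, and let $k=\deg P_0\le D$. The statement is invariant under linear changes of coordinates, so we may write
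$$P_0(z',z_n)=\prod_{j=1}^k(z_n-\alpha_j(z')).$$

Consider the polynomial $\prod_{i\ne j}(Y-\alpha_i+\alpha_j)$ in $Y$. Its $\nu$-th coefficient after the leading one is a polynomial in $z'$ of degree at most $\nu$. Its constant term is, up to sign, the discriminant of $P_0$, which is nonzero. Let $\mathcal P'$ be the set of its nonzero coefficients. Their degrees sum to at most $D^4$. Induction gives a set $\mathcal Q'$, and we put
$$\mathcal Q=\mathcal Q'\cup\{\partial_n^jP_0:0\le j<k\}.$$
This satisfies the degree bound.

Let $x=(x',x_n)$ be general, and let $\iota',Q_1,\dots,Q_{n-1}$ be given by induction at $x'$. The discriminant does not vanish along $\iota'$, so the roots become holomorphic functions $\alpha_j(w')$ on $\Delta^{n-1}$. By (∗), each $\log|\alpha_i-\alpha_j|$ has bounded oscillation. By the Schwarz lemma, after shrinking the polydisc by a factor depending only on $n,D$ and rescaling, we have
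$$|(\alpha_i-\alpha_j)(w')-(\alpha_i-\alpha_j)(0)|\le\tfrac18|(\alpha_i-\alpha_j)(0)|.$$

Let $\alpha_1(0)$ be a root nearest to $x_n$, let $\rho=|x_n-\alpha_1(0)|>0$, and define
$$\iota(w',w_n)=\big(\iota'(w'),\ x_n+\alpha_1(w')-\alpha_1(0)+\rho w_n/4\big).$$
This map is injective. Since $|(\alpha_1-\alpha_j)(0)|\le2|x_n-\alpha_j(0)|$, each factor $z_n-\alpha_j$ differs along $\iota$ from its value at $x$ by at most $\frac12|x_n-\alpha_j(0)|$. Every $P\in\mathcal P$ is a constant times a product of at most $D$ such factors. This gives the oscillation bound.

Choose $Q_n$ among the $\partial_n^jP_0$, $0\le j<k$, to maximise $\lambda=|\partial_n\log Q_n(x)|$. Then $|\partial_n^jP_0(x)|\le\lambda^j|P_0(x)|$ for all $j$. Taylor expansion of $P_0(x',\alpha_1(0))=0$ about $x$ gives $1\le e^{\lambda\rho}-1$, so $\lambda\rho\ge\log2$. The matrix in the statement is block triangular, and its last diagonal entry has modulus $\lambda\rho/4$. This completes the induction. ∎

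For a rational function $Q$ on $X$, put $\eta_Q=\frac i{2\pi}\,d\log Q\wedge\overline{d\log Q}$.

**Proposition 6.** *Let $s_1,\dots,s_p$ be nonzero sections of $kL$. There is a finite set $\mathcal Q$ of rational functions $Q=p_Q/q_Q$, with $p_Q,q_Q\in H^0(X,k_QL)$, $k_Q\ge1$ and*
$$\sum_Qk_Q\lesssim(pk)^{2\cdot4^{n-1}},$$
*such that almost every $x\in X$ has a neighbourhood $U_x$ with*
$$\operatorname{osc}_{U_x}\log|s_j|\le a\quad(1\le j\le p),\qquad\mu(U_x)\Big(\sum_Q\eta_Q\Big)^n\ge a^{-1}\mu\quad\text{at }x.$$
*The constant $a$ depends on $X,L$, the reference data, $p$ and $k$, but not on the sections.*

*Proof.* General sections $z_0,\dots,z_n$ of $L$ define a finite map $\pi:X\to\mathbb P^n$ of degree $V$. At any prescribed finite set of points, a general such map is étale and has $z_0\neq0$. By induction on the dimension of the bad locus, we can fix $n+1$ such maps so that at every point one of them has these two properties.

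By compactness, each $x$ then admits one of these maps $\pi$, with $\pi(x)$ in a fixed bounded subset of $\mathbb C^n$, and a local inverse through $x$ on a ball of fixed radius about $\pi(x)$. On this ball $\log|z_0|$ is uniformly bounded and $\mu$ is uniformly comparable to Lebesgue measure.

For each $\pi$, the function $s_j/z_0^k$ satisfies its characteristic equation, which is monic of degree $V$. The coefficients are polynomials on $\mathbb C^n$ of degree at most $Vk$, and the last one is nonzero. Apply Lemma 5 to all the nonzero coefficients together with the coordinate functions. Their degrees sum to $\lesssim pk$. Let $\mathcal Q$ be the union over $\pi$ of the resulting sets, pulled back to $X$.

For general $x$, let $\iota$ be the polydisc at $\pi(x)$. The coordinate functions are uniformly bounded along $\iota$. By the Schwarz lemma, $\iota(\epsilon\Delta^n)$ lies in the ball above for a uniform $\epsilon>0$. Let $U_x$ be its lift to $X$.

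The oscillation bound follows from (∗). Injectivity and the submean inequality bound $\mu(U_x)$ below by a uniform multiple of $|\det d\iota(0)|^2$. The determinant bound in Lemma 5 then gives the second assertion. ∎

## 5. The approximation

Fix $r\ge r_0(n,V)$ and put
$$\beta=\big\lfloor r^{1/(8(n+1)4^n)}\big\rfloor,\qquad l=\beta^2,\qquad l'=l+n+2.$$
We take $r_0$ large enough that $\beta\ge n+2$. Note that $\beta^{-2^{-n}}\lesssim r^{-\gamma}$.

Let $v\in\mathcal E^1$ be $H$-invariant and let $b\ge1$. A *$b$-approximant* of $v$ is an $H$-invariant function
$$v'=\tfrac1l\log\sum a_j|s_j|^2\qquad\text{with}\qquad\|v'-\mathcal Dv\|\le b,$$
where $a_j>0$ and $(s_j)$ is a basis of $H^0(X,l'L)$. For example, $\mathcal Dv$ is one. The extra freedom is needed only in §6.

**Proposition 7.** *There is a constant $S_0$, depending on the same data as $O(1)$, with the following property. Let $\varphi\in\mathcal E^1$ be $H$-invariant with $\sup\varphi=0$. Let $b\ge1$, and let $S$ be a real number with $S\ge\max\{\operatorname{Ent}(\varphi),S_0b\}$. For any choice of $b$-approximants in Steps 1 and 2 below, the potential $u\in\mathcal H_r^H$ defined in Step 4 satisfies*
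$$\max\{M(u)-M(\varphi),\ |J_T(u)-J_T(\varphi)|,\ I(u,\varphi)\}\lesssim r^{-\gamma}S.$$

Theorem D follows on taking $b=1$ and $S=\operatorname{Ent}(\varphi)+S_0$.

*Proof.* Put $\tau=S/\beta$. Choose $S_0$ so large that each of the finitely many terms $O(1)$ and $O(b)$ below is at most $\tau$. By (2.5), $J(\varphi)\lesssim S$.

**Step 1: regularisation.** Let $\varphi'$ be a $b$-approximant of $\varphi$. By the Aubin–Yau theorem there is a unique smooth Kähler potential $\psi$ with

$$F_\psi=(\beta+2)\psi-\beta\varphi'.\tag{5.1}$$

It is $H$-invariant by uniqueness. Lemma 4 and the maximum principle give

$$\|\varphi'\|+\|\psi\|\lesssim\beta^{2n}S.\tag{5.2}$$

By (2.3),
$$\begin{aligned}\operatorname{Ent}(\varphi)-\operatorname{Ent}(\psi)&\ge\int F_\psi(\mu_\varphi-\mu_\psi)\\&=\beta I(\varphi,\psi)+2\int\psi(\mu_\varphi-\mu_\psi)-\beta\int(\varphi'-\varphi)(\mu_\varphi-\mu_\psi).\end{aligned}$$
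By (3.2) and (2.3), $\varphi'-\varphi\ge-O(b)$ and $\int(\varphi'-\varphi)\mu_\varphi\le S/l+O(b)$. Hence
$$\operatorname{Ent}(\psi)+\beta I(\varphi,\psi)\le\operatorname{Ent}(\varphi)+2\int\psi(\mu_\psi-\mu_\varphi)+C\tau.$$
The last integral is at most $\int(\sup\psi-\psi)\mu_\varphi\lesssim S$. Therefore

$$\operatorname{Ent}(\psi)+J(\psi)\lesssim S,\qquad I(\varphi,\psi)\lesssim\tau.\tag{5.3}$$

Estimating the same integral again, now by Lemma 1(a), gives

$$\operatorname{Ent}(\psi)\le\operatorname{Ent}(\varphi)+C\beta^{-1/2}S.\tag{5.4}$$

**Step 2: an algebraic density.** Let $\psi'$ be a $b$-approximant of $\psi$. Put $\kappa=l/(l+\beta+2)$ and
$$G=\kappa\big((\beta+2)\psi'-\beta\varphi'\big)=\kappa F_\psi+(1-\kappa)\,l(\psi'-\psi).$$
Hölder's inequality and (3.2) give $\int e^G\mu\le e^{O(b)}$. Also $G\ge\kappa F_\psi-O(b)$ and $1-\kappa\lesssim1/\beta$. With (5.2) and (5.3), this gives

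$$\int G\,\mu_\psi\ge\operatorname{Ent}(\psi)-C\tau,\qquad\|F_\psi\|+\|G\|\lesssim\beta^{2n+2}\tau.\tag{5.5}$$

Apply Proposition 6 to the two bases defining $\varphi'$ and $\psi'$. Since $h^0(l'L)\lesssim l^n$, we get a set $\mathcal Q$ with
$$D:=\sum_Qk_Q\lesssim\beta^{(n+1)4^n}.$$
The set $\mathcal Q$ depends only on the two bases, and not on the coefficients $a_j$. The function $G$ has oscillation $O(1)$ on $U_x$, so $e^{G(x)}\mu(U_x)\le e^{O(b)}$. Consequently

$$e^G\mu\le e^{O(b)}\Big(\sum_Q\eta_Q\Big)^n\quad\text{almost everywhere.}\tag{5.6}$$

**Step 3: a dominating Fubini–Study metric.** Rescale so that $\sup|p_Q|=\sup|q_Q|=1$. This does not change $\eta_Q$. Put
$$N=C_1D\beta^{2n+2},\qquad m=1+(2N+1)D,$$
where the integer $C_1=C_1(n,V)$ is chosen, using (5.5), so that $N\tau/(2VD)\ge\|F_\psi\|+\|G\|$. Then
$$m^2N\lesssim D^5\beta^{6n+6}\lesssim\beta^{7(n+1)4^n}\le r^{7/8}.$$
After enlarging $r_0(n,V)$, we therefore have

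$$m^2N\le r,\qquad\Lambda:=(n+1)m+1\le r.\tag{5.7}$$

Define $\chi_1\in\mathcal F_m$ by

$$m\chi_1=\chi_0+\sum_{Q\in\mathcal Q}\ \sum_{j=-N}^N\log\big(|q_Q|^2+e^{j\tau}|p_Q|^2+e^{-N\tau}e^{k_Q\chi_0}\big).\tag{5.8}$$

Then $\|\chi_1\|\le N\tau+O(1)$. Since $m\omega_{\chi_1}\ge\omega_{\chi_0}$, we also have $F_{\chi_1}\ge-O(1)$.

Let $\Omega$ be the set where $|p_Q|^2\ge e^{-N\tau}$ and $|q_Q|^2\ge e^{-N\tau}$ for all $Q$. At a point of $\Omega$, each $Q$ admits $j\in[-N,N]$ with $e^{-\tau}\le e^{j\tau}|Q|^2\le1$. For this $j$, the argument of the logarithm in (5.8) is at most $3|q_Q|^2$. By (2.6), that term contributes at least $e^{-\tau}\eta_Q/9$ to $m\omega_{\chi_1}$. So (5.6) gives
$$F_{\chi_1}\ge G-n\tau-O(b)\quad\text{almost everywhere on }\Omega.$$

Applying (2.4) to $k_Q^{-1}\log|p_Q|^2$ and $k_Q^{-1}\log|q_Q|^2$ gives $\mu(X\setminus\Omega)\le O(1)e^{-N\tau/(2VD)}$. By the choice of $C_1$, the integral of $e^{G-F_{\chi_1}}\mu_\psi$ over $X\setminus\Omega$ is $O(1)$. Thus

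$$\int e^{G-F_{\chi_1}}\mu_\psi\le e^{n\tau+O(b)}.\tag{5.9}$$

We now restore invariance. Define $\chi\in\mathcal F_m$ by $e^{m\chi}=\int_He^{m\chi_1\circ g}\,dg$, using the Haar probability measure. Let $P$ be the semipositive Hermitian tensor on $H^0(X,mL)$ representing $e^{m\chi_1}$. Let $\bar P$ be its average, and put $\nu=h^0(mL)$.

On the range of $\bar P$, the number $\operatorname{tr}(\bar P^{-1}(g\cdot P))$ is independent of $g$, and its average is at most $\nu$. Hence $P\le\nu\bar P$. In other words, $e^{m\chi}-\nu^{-1}e^{m\chi_1}$ is a sum of squared norms of sections. So (2.6) gives
$$\omega_\chi\ge\nu^{-2}e^{2m(\chi_1-\chi)}\omega_{\chi_1}.$$

For fixed $x$, the function $g\mapsto e^{m(\chi_1-\chi)(gx)}$ has mean $1$ and is at most $\nu$. It is therefore at least $1/2$ on a set of measure at least $1/(2\nu)$. For $g$ in this set, $F_\chi(x)=F_\chi(gx)\ge F_{\chi_1}(gx)-O(1)$. It follows that
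$$F_\chi\ge-O(1),\qquad e^{-F_\chi}\le O(1)\int_He^{-F_{\chi_1}\circ g}\,dg.$$
Since $G$ and $\mu_\psi$ are invariant, (5.9) holds for $\chi$ as well. Jensen's inequality and (5.5) now give

$$\operatorname{Ent}(\psi)-\int F_\chi\,\mu_\psi\lesssim\tau.\tag{5.10}$$

Finally, put $w=(F_\chi+(n+1)m\chi)/\Lambda$. By (2.7), $w$ is $\omega$-psh and $\|\chi\|+\|w\|\lesssim N\tau$.

**Step 4: the Bergman potential.** Define

$$\Phi=(r-\Lambda)\psi+(n+1)m\chi,\qquad u=\tfrac1r\mathcal B_r(\Phi)\in\mathcal H_r^H.\tag{5.11}$$

By (3.1) and (5.2), $\|u\|+\|\psi\|\lesssim N\tau$. Put $f=ru-\Phi$. Then
$$r(u-\psi)=(f-F_\chi)+\Lambda(w-\psi).$$
Lemma 3 gives $f-F_\chi\ge-C$. By (3.1), (2.3) and (5.10), $\int(f-F_\chi)\mu_\psi\lesssim\tau$.

Integrate the displayed identity against $\mu_\psi-\mu_u$. Lemma 1(a), with $CN\tau$ in place of $S$, gives
$$rI(u,\psi)\lesssim\tau+m\sqrt{N\tau\,I(u,\psi)}.$$
Since $m^2N\le r$, we conclude that

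$$rI(u,\psi)\lesssim\tau.\tag{5.12}$$

By (5.3) and the quasi-triangle inequality, $I(u,\varphi)\lesssim S/\beta$ and $J(u)\lesssim S$.

**Step 5: the entropy of $u$.** Put
$$g=\log(1+e^{F_u})+\sup u-u\ge0,\qquad\Lambda'=(n+1)r+1,\qquad\varepsilon=\beta^{-1/2}.$$
By (2.7), $dd^c\log(1+e^{F_u})\ge-(n+1)r\omega_u-\omega$. Hence $dd^cg\ge-\Lambda'\omega_u$, and $v=u+\varepsilon g/\Lambda'$ satisfies $\omega_v\ge(1-\varepsilon)\omega_u$. Three applications of (2.1) give
$$\begin{aligned}\frac\varepsilon{\Lambda'}(1-\varepsilon)^n\int g\,\mu_u&\le E(v)-E(u)\\&\le\int(v-\psi)\mu_\psi+\int(\psi-u)\mu_u=\frac\varepsilon{\Lambda'}\int g\,\mu_\psi+I(u,\psi).\end{aligned}$$

By (5.12), $\Lambda'I(u,\psi)/\varepsilon\lesssim\varepsilon S$. By (2.3) and (2.5),
$$\int g\,\mu_\psi\le\operatorname{Ent}(\psi)+\log2+\int(\sup u-u)\mu_\psi\lesssim S.$$
Thus $\int g\,\mu_u\le\int g\,\mu_\psi+C\varepsilon S$. Since $g\ge F_u+\sup u-u$, this yields
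$$\operatorname{Ent}(u)\le\operatorname{Ent}(\psi)+\int u(\mu_u-\mu_\psi)+C\varepsilon S.$$
The integral is $\lesssim\varepsilon S$ by Lemma 1(a). With (5.4), we obtain $\operatorname{Ent}(u)\le\operatorname{Ent}(\varphi)+C\varepsilon S$.

Finally, Lemma 1(b) gives $|R(u)-R(\varphi)|+|J_T(u)-J_T(\varphi)|\lesssim\beta^{-2^{-n}}S$. This proves the proposition. ∎

## 6. Proof of Theorem A

We run the construction along a destabilising ray and show that the output follows a Bergman ray. The first lemma is the standard ray construction of [BBJ, Hi1, Li].

**Lemma 8.** *Suppose $M$ is $T^{\mathbb C}$-invariant and $\delta'>\sigma$. There is an $H$-invariant psh geodesic ray $\varphi_t\in\mathcal E^1$ with*
$$\sup\varphi_t=0,\qquad E(\varphi_t)=-t,\qquad J_T(\varphi_t)=t+O(1),\qquad M(\varphi_t)\le M(0)+\delta't.$$

*Proof.* Choose $\varphi^j\in\mathcal H^H$ with $M(\varphi^j)-\delta'J_T(\varphi^j)\to-\infty$. Acting by $T^{\mathbb C}$ and adding constants, arrange that $J(\varphi^j)\le J_T(\varphi^j)+1$ and $\sup\varphi^j=0$. Since $M\ge-CJ-O(1)$, we have $t_j:=-E(\varphi^j)\to\infty$. For large $j$, $M(\varphi^j)\le M(0)+\delta't_j$.

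Let $(\varphi^j_t)_{0\le t\le t_j}$ be the psh geodesic from $0$ to $\varphi^j$. Along psh geodesics starting at $0$, the functionals $\sup$ and $E$ are affine [Da], and $M$ is convex [BB, BDL1]. So $\varphi^j_t$ has the three properties that do not involve $J_T$.

For $\xi\in\operatorname{Lie}T^{\mathbb C}$, the path $e^{t\xi}\cdot\varphi_t^j$, suitably normalised, is again a geodesic from $0$. By (2.2),
$$J(e^{t\xi}\cdot\varphi^j_t)=\frac t{t_j}J(e^{t_j\xi}\cdot\varphi^j)+O(1)\ge t-O(1).$$

The entropies of $\varphi_t^j$ are bounded for bounded $t$. Sets of sup-normalised potentials with bounded entropy are $d_1$-compact [BBEGZ]. By Arzelà–Ascoli, a subsequence converges to a psh geodesic ray. All the bounds pass to the limit, because $M$ is $d_1$-lower semicontinuous while $\sup$, $E$ and $J(g\cdot\,)$ are continuous. ∎

We regard a path $\Phi_t$ as the function $\Phi_{\operatorname{Re}z}(x)$ on $X\times\{\operatorname{Re}z>0\}$. The next lemma is closely related to [Be2].

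**Lemma 9.** *Let $\Phi_t$ be $H$-invariant weights with $e^{-\Phi_t}$ integrable and $\Phi_t\le a(1+t)$ for some $a$. Suppose that $\Phi$ is quasi-psh on the product, with $p\omega-\theta+dd^c\Phi\ge0$. Then there is a Bergman ray $v_t\in\mathcal H_p^H$, with real weights, such that $\|\mathcal B_p(\Phi_t)-pv_t\|=o(t)$.*

*Proof.* Let $P_t$ be the Hermitian form on $H^0(X,pL)^*$ dual to $\int|s|^2e^{-\Phi_t}\mu$. Then $e^{\mathcal B_p(\Phi_t)(x)}=P_t(\mathrm{ev}_x)$, where evaluation is taken in a unit frame. By positivity of direct images [Be1, BP], $\log P_{\operatorname{Re}z}(\xi(z))$ is subharmonic for every holomorphic $\xi(z)$. Use $P_1$ to identify Hermitian forms with matrices.

For $k>2$, put $P^k_t=(P_k)^{(t-1)/(k-1)}$. In a suitable orthonormal basis, $P_t^k=\operatorname{diag}(e^{\lambda_j(t-1)})$. Apply the maximum principle on the strip $1\le\operatorname{Re}z\le k$ to the sections $\xi(z)=(c_je^{-\lambda_j(z-1)/2})_j$, which have constant $P^k$-norm. This gives $P_t\le P_t^k$ on $[1,k]$. The same argument then gives $P^k_t\le P_t^{k'}$ on $[1,k]$ for $k'>k$.

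The growth assumption bounds $P_2^k$ from above. So $P_2^k$ increases to a positive definite matrix $W$ commuting with $H$, and $P_t\le W^{t-1}$ for $t\ge1$. Moreover
$$\frac{\log\det P_k}{k-1}=\log\det P_2^k\longrightarrow\log\det W.$$
These two facts imply $e^{-o(t)}W^{t-1}\le P_t\le W^{t-1}$. Take $pv_t(x)=\log W^{t-1}(\mathrm{ev}_x)$. ∎

**Lemma 10.** *The functionals $M$ and $J_T$ are Lipschitz on $\mathcal H_r^H$ for the sup norm.*

*Proof.* For $R$ and $J$ this follows from their derivatives, and it then follows for $J_T$. By (2.3),
$$\operatorname{Ent}(u)-\operatorname{Ent}(v)\le\int F_u(\mu_u-\mu_v)=\frac1V\sum_{j=0}^{n-1}\int(u-v)\,dd^cF_u\wedge\omega_u^j\wedge\omega_v^{n-1-j}.$$
By (2.7), $dd^cF_u$ is a difference of two semipositive forms in $((n+1)r+1)c_1(L)$. So the right side is $\lesssim r\|u-v\|$. ∎

*Proof of Theorem A.* Assume $\sigma_r^{\rm tc}\ge\delta$. We may also assume $\sigma<\delta$. The product configurations of a cocharacter of $T$ and of its inverse have $J_T^{\rm NA}=0$, so both have $M^{\rm NA}\ge0$. Hence the Futaki character vanishes on $\operatorname{Lie}T$, and $M$ is $T^{\mathbb C}$-invariant.

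Fix $\delta'\in(\sigma,\delta]$ and take the ray $\varphi_t$ of Lemma 8. By Lemma 1, there is $A$ with $1\le A\lesssim1+|\delta|$ such that $\operatorname{Ent}(\varphi_t)\le At$ for large $t$. We apply the construction of §5 to $\varphi_t$ with $S=At$, making the following choices.

*The choice in Step 1.* Lemma 9, applied to $l\varphi_t$ with $p=l'$, gives
$$\varphi_t'=\tfrac1l\log\sum e^{\lambda_jt}|s_j|^2,\qquad\|\varphi'_t-\mathcal D\varphi_t\|=o(t),$$
with a basis independent of $t$. The solutions $\psi_t$ of (5.1) depend smoothly on $t$ and grow at most linearly. On the product,
$$\eta:=(\beta+2)\omega-\theta+\beta\,dd^c\varphi'\ge\Big(1-\frac{n+2}\beta\Big)\omega\ge0.$$

By the theorem of Schumacher and Păun [Sch, Pă], this implies $\omega+dd^c\psi\ge0$ on the product. We recall the reason. Let $Z$ be the horizontal lift of $\partial_z$ for the form $\omega+dd^c\psi$, and let $c$ be the value of this form on $(Z,\bar Z)$. Differentiating (5.1) gives, on each fibre and with the usual normalisations, Schumacher's identity
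$$(\beta+2-\Delta_{\omega_{\psi_t}})c=|\bar\partial Z|^2+\eta(Z,\bar Z).$$
The maximum principle then gives $c\ge0$.

*The choice in Step 2.* Lemma 9 now applies to $l\psi_t$. It gives $\psi'_t$, again defined by a basis independent of $t$, with $\|\psi_t'-\mathcal D\psi_t\|=o(t)$.

Thus $\varphi'_t$ and $\psi'_t$ are $b(t)$-approximants with $b(t)=o(t)$, and $At\ge S_0b(t)$ for large $t$. Proposition 7 yields $u_t\in\mathcal H_r^H$ such that, for large $t$,

$$M(u_t)\le(\delta'+CAr^{-\gamma})t,\qquad|J_T(u_t)-t|\le CAr^{-\gamma}t.\tag{6.1}$$

Since the two bases are fixed, $\mathcal Q$, $N$ and $m$ do not depend on $t$. The parameter $\tau=At/\beta$ is linear in $t$. So (5.8) and its $H$-average $\chi_t$ define $\omega$-psh functions on the product, of at most linear growth. The weight (5.11) therefore satisfies $r\omega-\theta+dd^c\Phi\ge\omega-\theta\ge0$.

By Lemma 9, $u_t$ is within $o(t)$ of a Bergman ray in $\mathcal H_r^H$. Perturb the weights of this ray to rational numbers, keeping the eigenspaces. By Lemma 10, if the perturbation is small enough, the new ray still satisfies (6.1) with $2C$ in place of $C$.

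Up to rescaling $t$, this ray is that of an $H$-equivariant test configuration of exponent $r$. The hypothesis and (2.8) give
$$\delta'+2CAr^{-\gamma}\ge\delta-2|\delta|CAr^{-\gamma}.$$
Since $A\lesssim1+|\delta|$, letting $\delta'\downarrow\sigma$ proves the theorem. ∎

## 7. Proof of Theorem C

As in Blum–Liu's work on Fano varieties [BL], the point is that a threshold is approximated uniformly by constructible functions. Replace the polarisation by a multiple so that (N) holds on every fibre. We may assume that the Hilbert polynomial is constant.

**Lemma 11.** *Suppose $T^{\mathbb C}$ acts fibrewise on the polarised family, and take $H=T$. For $r\ge2$, the function $b\mapsto\sigma_r^{\rm tc}(X_b,L_b)$ takes finitely many values and has constructible level sets.*

*Proof.* After stratifying $B$, we may identify the spaces $H^0(X_b,rL_b)$ with a fixed $T$-module $W$. We may also assume that the Chow form $\mathsf R_b$ and the hyperdiscriminant $\mathsf D_b$ of $X_b\subset\mathbb P(W^*)$ depend algebraically on $b$. Fix a weight basis of $W$, and let $\Gamma$ be the centraliser of $T$ in $\mathrm{GL}(W)$.

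By Paul [Pa] and Zhang [Zh], the Fubini–Study potential $u_g$ associated with $g\in\mathrm{GL}(W)$ satisfies, up to terms bounded in $g$,
$$M(u_g)=a_1\log|g\cdot\mathsf D_b|-a_2\log|g\cdot\mathsf R_b|,\qquad E(u_g)=a_3\log|g\cdot\mathsf R_b|.$$
The constants $a_i$ depend only on $r$ and the Hilbert polynomial. Also $\sup u_g=\frac2r\log|g|$ up to a bounded term.

Every one-parameter subgroup of $\Gamma$ has the form $g^{-1}\lambda g$, with $g\in\Gamma$ and $\lambda$ diagonal. By these formulas, its invariants $M^{\rm NA}$ and $J^{\rm NA}$ depend only on $\lambda$ and on the pair
$$\big(\operatorname{supp}(g\cdot\mathsf R_b),\ \operatorname{supp}(g\cdot\mathsf D_b)\big),$$
where $\operatorname{supp}$ denotes the set of weights of the diagonal torus that occur. The same holds for $J_T^{\rm NA}$, because a twist by $T$ only changes $\lambda$.

So $\sigma_r^{\rm tc}(X_b,L_b)$ is determined by which of the finitely many possible pairs occur as $g$ ranges over $\Gamma$. For each pair, the set of $(g,b)$ realising it is constructible. Its image in $B$ is constructible by Chevalley's theorem. ∎

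**Proposition 12.** *Suppose in addition that $T^{\mathbb C}$ is a maximal torus of every $\operatorname{Aut}(X_b,L_b)$. Then the cscK locus $U\subset B$ is Zariski open.*

*Proof.* The constants in Corollary B are the same for all fibres. Hence
$$U=\bigcup_{r\ge r_0}U_r,\qquad U_r=\{b:\sigma_r^{\rm tc}(X_b,L_b)\ge3Cr^{-\gamma}\},$$
and each $U_r$ is constructible by Lemma 11.

Over a smooth base, the cscK locus is open in the Euclidean topology. Indeed, since $T$ is maximal, the equivariant implicit function theorem [LS, RST] gives extremal metrics on the fibres near a cscK fibre, with extremal field in $\operatorname{Lie}T$. The Futaki character of $T$ is locally constant, being determined by the weights on the spaces $H^0(X_b,kL_b)$. So it vanishes on these fibres, and the metrics are cscK.

Let $Z$ be an irreducible component of the Zariski closure of $B\setminus U$. Then $Z\setminus U$ is Zariski dense in $Z$. Suppose that $Z$ meets $U$. On a resolution of $Z$, the preimage of $U$ is nonempty and Euclidean open. By Baire's theorem, it is not contained in a countable union of proper subvarieties. So some $U_r\cap Z$ is Zariski dense in $Z$.

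Being constructible, $U_r\cap Z$ contains a nonempty Zariski open subset of $Z$. This contradicts the density of $Z\setminus U$. Hence $B\setminus U$ is Zariski closed. ∎

*Proof of Theorem C.* The groups $\operatorname{Aut}(X_b,L_b)$ form an affine group scheme of finite type over $B$. By semicontinuity of dimension, the set where $\operatorname{Aut}(X_b,L_b)/\mathbb C^*$ is finite is Zariski open. Over this set the scalars form a maximal torus, so Proposition 12 gives the second assertion.

For the first assertion, Noetherian induction reduces us to proving constructibility over some dense open subset of an irreducible $B$. Choose a maximal torus in the automorphism group of the geometric generic fibre. It spreads out to a fibrewise torus action after a dominant, generically finite base change $B'\to B$.

After shrinking $B'$, the automorphism group scheme is smooth. The torus is then maximal in every fibre, by lower semicontinuity of the reductive rank [SGA3, XII.1.7]. By Proposition 12, the cscK locus in $B'$ is open, so its image in $B$ is constructible. The image of $B'$ contains a dense open subset of $B$, which finishes the proof. ∎
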